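\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\tr}{tr}

\title{The Optimal Exponent in the Robust Radical\\ Sylvester--Gallai Theorem for Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

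\begin{document}
\maketitle

\begin{abstract}
Let $\cF$ be a finite set of pairwise non-proportional irreducible complex forms of degree at most $d$. It is a $(\delta,d)$-radical Sylvester--Gallai configuration if, for each $P\in\cF$, at least a $\delta$ fraction of the other forms $F$ are such that $\rad(P,F)$ contains a third member of $\cF$. For $d=2$, Garg, Oliveira and Sengupta bounded the dimension of such a configuration by $O(\delta^{-54})$, and Peleg and Shpilka by $O(\delta^{-16})$.

We prove that for \emph{every} fixed degree $d$,
\[
\dim\spn\cF\le \delta^{-2-o(1)} .
\]
For every $d\ge2$ we also construct configurations of dimension $\Omega_d(\delta^{-2}\log^{d-2}(1/\delta))$. Hence the optimal exponent is $2$, independently of the degree, and the $o(1)$ cannot be removed when $d\ge3$.
\end{abstract}

\section{Introduction}\label{sec:intro}

The Sylvester--Gallai (SG) theorem says that a finite set of real points is collinear if no line meets it in exactly two points. Over $\bC$ the same hypothesis forces the set into a plane, by a theorem of Kelly \cite{Kel86}. In both cases many dependencies among triples bound the dimension of the whole set. Two extensions of this principle are relevant here.

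\paragraph{Robust configurations.}
Suppose only that each point forms a collinear triple with a $\delta$ fraction of the others. Barak, Dvir, Wigderson and Yehudayoff \cite{BDWY11}, motivated by locally correctable codes, showed that the dimension is $O(\delta^{-2})$. Dvir, Saraf and Wigderson \cite{DSW14a} obtained the optimal order $O(\delta^{-1})$.

\paragraph{Configurations of higher degree.}
As part of a program for identity testing of depth-four circuits, Gupta \cite{Gup14} replaced points by irreducible forms of bounded degree, and collinearity by the condition $G\in\rad(P,F)$. When every pair satisfies this condition, the dimension is bounded in terms of the degree. This was proved by Shpilka for quadratics \cite{Shp20}, and by Oliveira and Sengupta for cubics and then for all degrees \cite{OS22,OS24}.

\medskip
The two extensions were combined, for quadratics, by Garg, Oliveira and Sengupta \cite{GOS22} and by Peleg and Shpilka \cite{PS22}. Their bounds are $O(\delta^{-54})$ and $O(\delta^{-16})$ respectively. We determine the correct power of $1/\delta$ in every degree.

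\subsection{Main results}

A \emph{form} is a homogeneous polynomial in $\bC[x_1,\dots,x_n]$. For $d=2$ the following is the definition used in \cite{GOS22}.

\begin{definition}[$(\delta,d)$-radical SG configuration]\label{def:sg}
Let $0<\delta\le1$ and $d\ge1$. A finite set $\cF$ of irreducible forms is a \emph{$(\delta,d)$-radical SG configuration} if:
\begin{enumerate}
\item every form in $\cF$ has degree at most $d$;
\item no two forms in $\cF$ are proportional;
\item every $P\in\cF$ has at least $\delta(|\cF|-1)$ \emph{neighbors}, that is, forms $F\in\cF\setminus\{P\}$ with $|\rad(P,F)\cap\cF|\ge3$.
\end{enumerate}
\end{definition}

Throughout, $\kappa:=\log(16/\delta)$, and $C_d$ denotes a constant that depends only on $d$.

\begin{theorem}[Robust radical SG theorem]\label{thm:main}
Every $(\delta,d)$-radical SG configuration $\cF$ satisfies
\[
\dim\spn\cF\le\delta^{-2}\exp\big(C_d\sqrt{\kappa}\,\log\kappa\big).
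\]
In particular, $\dim\spn\cF=O_{d,\eta}(\delta^{-2-\eta})$ for every $\eta>0$.
\end{theorem}

The exponent is best possible for all $d\ge 2$. Moreover, the cleaner bound $O_d(\delta^{-2})$ is false for all $d\ge3$.

\begin{theorem}[Lower bound]\label{thm:lower}
For every $d\ge2$ and every sufficiently small $\delta>0$, there is a $(\delta,d)$-radical SG configuration with $\dim\spn\cF=\Omega_d(\delta^{-2}\kappa^{d-2})$.
\end{theorem}

The dimension is small for a structural reason: the entire configuration splits into about $\delta^{-2}$ very small pieces.

\begin{theorem}[Covering theorem]\label{thm:cover}
Every $(\delta,d)$-radical SG configuration is a union of at most $\delta^{-2}\exp(C_d\sqrt\kappa\log\kappa)$ subsets, each of transcendence degree at most $\exp(C_d\sqrt\kappa\log\kappa)$.
\end{theorem}

Here the exponent $2$ is needed even for $d=1$. The $\binom k2$ forms $x_i-x_j$ with $1\le i<j\le k$ give $\delta=4/(k+1)$, and a space of dimension $s$ contains at most $\binom{s+1}2$ of them.

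A much shorter use of the same tools bounds the transcendence degree of the whole configuration. We record this because it removes the $o(1)$ in the setting of \cite{GOS22}.

\begin{proposition}\label{prop:trdeg}
Every $(\delta,d)$-radical SG configuration has transcendence degree $O_d(\delta^{-1})$. For $d=2$ it therefore has dimension $O(\delta^{-2})$.
\end{proposition}

Theorem~\ref{thm:main} cannot follow from a bound on the transcendence degree alone. That degree can be of order $1/\delta$, and forms of degree $d$ in $1/\delta$ variables span a space of dimension about $\delta^{-d}$.

\subsection{High-level ideas of the proof of Theorem~\ref{thm:main}}

We first make the problem linear. Fix a generic three-dimensional subspace of $\bC^n$, and let $U_F$ be the span of the gradients of $F$ at its points. Then $\dim U_F\le\binom{d+1}2$. A resultant computation shows that $G\in\rad(P,F)$ places some gradients of $P$ in $U_F+U_G$, however singular the intersection is. We obtain an arrangement of $m=|\cF|$ subspaces together with weights $w(x,y,z)$ on triples. Each pair carries weight at most $1$, and each $x$ carries weight at least $m/K$, where $K=O_d(1/\delta)$.

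Let $B\subseteq\cF$ be a basis of $\spn\cF$. It suffices to find a $K^{-2-o(1)}$ fraction of $B$ whose subspaces span dimension $K^{o(1)}$, since those forms span dimension at most $K^{o(d)}$. The source of the exponent is the trilinear form $\Omega(f,g,h)=\sum w(x,y,z)f(x)g(y)h(z)$, which satisfies
\[
\frac{\Omega(\one_B,\one,\one)}{\|\one_B\|_2\|\one\|_2\|\one\|_2}\ge\frac{\sqrt{|B|}}{K}.
\]
So $\Omega$ has large norm once $|B|$ is much larger than $K^2$.

We maximize $\Omega$ over unit vectors of $\ell^p$, with $p$ slightly below $2$. A maximizer defines a random triple, and maximality gives a hypercontractive inequality for each pair of its coordinates. The associated operators therefore have few large singular values. On the other hand, among three dependent subspaces some two are correlated, in every inner product. If the subspaces of the random triple were spread over many dimensions, a suitable inner product would turn these correlations into many large singular values. Hence the maximizer concentrates on a subspace of small dimension.

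Passing from $\ell^2$ to $\ell^p$ costs a small power of $m$, and $m$ is not bounded in terms of $K$. We therefore run the argument twice.
\begin{enumerate}
\item With $p=5/3$, we group all but $m/4K$ of the elements into $O(K^7)$ parts, each of dimension $(\log K)^{O_d(1)}$. This says nothing yet about $B$, which may lie entirely among the leftover elements.
\item With $p$ close to $2$, we let $g$ and $h$ be constant on these parts. The cost is now only a small power of $K$, and we obtain the required subset of $B$.
\end{enumerate}

\subsection{Related work}

\paragraph{Comparison with \cite{GOS22,PS22}.}
These are the closest earlier results. Both classify the ways in which the radical of two quadratics can contain a third, and treat each case separately. The theorem of \cite{PS22} is stated for irreducible quadratics, with a remark that linear forms may be added. Its authors suggest that the true bound is $O(1/\delta)$. Theorem~\ref{thm:lower} rules this out when linear forms are allowed, as they are in \cite{GOS22}.

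\paragraph{Higher degree.}
The results of \cite{OS22,OS24}, and the product version in \cite{GOS25}, are stated for $\delta=1$. Our proof does not use them, and it needs neither a classification of ideals nor strong algebras.

\paragraph{Origins of the tools.}
SG theorems for subspace arrangements appear in \cite{DH16,DGOS18}. The scaling in Lemma~\ref{lem:scaling} is a variant of theorems of Barthe \cite{Bar98} and Forster \cite{For02}, and its proof follows the compactness argument of \cite{BCCT08}. Using such a scaling to extract correlations from local dependencies is an idea of Dvir, Saraf and Wigderson \cite{DSW14b}, developed for subspaces by Dvir and Hu \cite{DH16}. That expansion of small sets limits the number of large eigenvalues is due to Arora, Barak and Steurer \cite{ABS15}. Iterating a hypercontractive inequality is standard for Markov chains \cite{DS96}. Studying an extremal distribution through the inequalities it satisfies is in the spirit of \cite{GGMT25}. The last step of Theorem~\ref{thm:cover} combines duality with nets as in Alon and Kleitman \cite{AK92}.

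\subsection{Organization}

Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:ag} converts a configuration of forms into a weighted arrangement of subspaces. Section~\ref{sec:hyper} develops hypercontractive triples, our main analytic tool. The upper bounds are proved in Section~\ref{sec:proof} and the lower bound in Section~\ref{sec:lower}. Section~\ref{sec:conclusion} lists open problems, and Appendix~\ref{app:scaling} proves the scaling lemma.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $Z(\cdot)$ for zero sets in $\bC^n$. The differential of $F$ at $v$ is $dF(v)\in(\bC^n)^*$, and $\partial_\xi F$ is the derivative in the direction $\xi$. Logarithms are natural.

The norm $\|\cdot\|_p$ refers to counting measure, and $\|\cdot\|_{L^p}$ to the probability measure on the domain of the function. We put $p'=p/(p-1)$. The Hilbert--Schmidt norm is $\|\cdot\|_{\HS}$, and $\preceq$ is the positive semidefinite order.

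\subsection{Transcendence degree and linear span}

By the Jacobian criterion, the transcendence degree of a set of polynomials is the rank of their differentials at a generic point. The next lemma uses a faithful restriction, as in \cite{BMS13}.

\begin{lemma}\label{lem:span}
If $\cG$ is a set of polynomials of degree at most $d$ and $\trdeg\cG=s$, then $\dim\spn\cG\le\binom{s+d}{d}$.
\end{lemma}

\begin{proof}
Let $F_1,\dots,F_s\in\cG$ be algebraically independent. By the Jacobian criterion, they remain so on some affine subspace $A$ of dimension $s$. Every nonzero $H\in\spn\cG$ satisfies an equation $\sum_jc_j(F_1,\dots,F_s)H^j=0$, where the $c_j$ are polynomials and $c_0\ne0$. Hence $H|_A\neq0$. So restriction embeds $\spn\cG$ in the space of polynomials of degree at most $d$ in $s$ variables.
\end{proof}

\subsection{Scaling of subspace arrangements}

\begin{lemma}[Scaling]\label{lem:scaling}
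Let $(U_a)$ be a finite family of subspaces of dimension at most $\rho$ in a finite-dimensional complex space $V$. Let $\mu_a\ge0$ be weights and let $\sigma>0$. Then there are a subspace $W$ with $\dim W\le 2\rho\sigma^{-1}\sum_a\mu_a$ and a Hermitian inner product on $V/W$ such that
\[
\sum_a\mu_a\Pi_a\preceq\sigma I,
\]
where $\Pi_a$ is the orthogonal projection onto $(U_a+W)/W$.
\end{lemma}

\begin{lemma}[Dependence gives correlation]\label{lem:angle}
Let $U_1,U_2,U_3,W\subseteq V$ be subspaces with $U_1\cap(U_2+U_3)\not\subseteq W$. For every Hermitian inner product on $V/W$, the orthogonal projections $\Pi_i$ onto $(U_i+W)/W$ satisfy
\[
\tr(\Pi_1\Pi_2)+\tr(\Pi_1\Pi_3)+\tr(\Pi_2\Pi_3)\ge1/4 .
\]
\end{lemma}

\begin{proof}
There are $u_i\in(U_i+W)/W$, not all zero, with $u_1+u_2+u_3=0$. Let $u_i$ be the longest. Taking the inner product of the relation with $u_i$ gives some $j\ne i$ with $|\langle u_i,u_j\rangle|\ge\|u_i\|^2/2$. Then $\tr(\Pi_i\Pi_j)=\|\Pi_i\Pi_j\|_{\HS}^2\ge1/4$. The other two traces are nonnegative.
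\end{proof}

\section{Structural algebro-geometric results}\label{sec:ag}

In this section $\cF$ is a $(\delta,d)$-radical SG configuration with $m\ge2$ forms. By adding variables we assume $n\ge3$.

For $P\in\cF$, define an equivalence relation on $\cF\setminus\{P\}$ by
\[
F\sim_PG\iff F-\lambda G\in(P)\text{ for some }\lambda\in\bC^*,
\]
and write $[F]_P$ for the class of $F$. Equivalent forms have the same degree, because $(P)$ is a homogeneous ideal that contains neither of them.

\subsection{Gradients along a generic plane}

Let $k_0\subset\bC$ be the algebraic closure of the field generated by the coefficients of the forms in $\cF$. Choose $e_1,e_2,e_3\in\bC^n$ whose $3n$ coordinates are algebraically independent over $k_0$. This triple satisfies every nonempty Zariski open condition defined over $k_0$. Put $E=\spn(e_1,e_2,e_3)$. For a form $H$, define
\[
\bar H(t_1,t_2,t_3)=H(t_1e_1+t_2e_2+t_3e_3),\qquad U_H=\spn\{dH(v):v\in E\}.
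\]
For $F\in\cF$, let $C_F\subset\bP(E)$ be the curve $\bar F=0$.

The map $v\mapsto dH(v)$ on $E$ is homogeneous of degree $\deg H-1$ in three variables, so $\dim U_H\le\binom{\deg H+1}2$. A vector $\xi\in\bC^n$ annihilates $U_H$ exactly when $\partial_\xi H$ vanishes on $E$.

\begin{lemma}\label{lem:generic}
\begin{enumerate}
\item For $F\in\cF$, the form $\bar F$ is irreducible and $F(e_1)F(e_2)\ne0$. Distinct $F,G\in\cF$ have no common nonzero root in $\spn(e_1,e_2)$. In particular $\bar F$ and $\bar G$ are not proportional.
\item Let $P,F,G\in\cF$ be distinct with $\deg F=\deg G$. If $\bar F-\lambda\bar G\in(\bar P)$ for some $\lambda\in\bC$, then $F\sim_PG$.
\item Every $\cG\subseteq\cF$ satisfies $\trdeg\cG\le\dim\sum_{F\in\cG}U_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item 1 follows from Bertini's theorem and the fact that a general projective line misses a variety of codimension two. Item 3 is the Jacobian criterion at the generic point $e_1$.

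For item 2, suppose $F\not\sim_PG$. Then no nontrivial linear combination of $F$ and $G$ vanishes on $Z(P)$. So there are $v_1,v_2\in Z(P)$ with $F(v_1)G(v_2)\ne F(v_2)G(v_1)$. Choose $v_3\notin Z(P)$. Consider the condition that $\bar F$, $\bar G$ and the products of $\bar P$ with the monomials of degree $\deg F-\deg P$ (if any) are linearly independent. This is an open condition on $(e_1,e_2,e_3)$, defined over $k_0$. It holds at $(v_1,v_2,v_3)$, so it holds for our generic triple.
\end{proof}

\begin{lemma}[Factors]\label{lem:factor}
Let $i\in\{1,2\}$, and let $H$ be a nonzero form with coefficients in $k_0(e_i)$. Then $U_{H'}\subseteq U_H$ for every irreducible factor $H'$ of $H$.
\end{lemma}

\begin{proof}
Write $H=(H')^jH''$ with $H'\nmid H''$. After scaling, both factors are defined over the algebraic closure of $k_0(e_i)$. The two vectors $e_l$ with $l\ne i$ are generic over that field. So the restrictions of $H'$ and $H''$ to their span are nonzero and coprime, and hence so are $\bar H'$ and $\bar H''$.

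Let $\xi$ annihilate $U_H$. Differentiating $H$, restricting to $E$ and cancelling $(\bar H')^{j-1}$ gives
\[
j\,\bar H''\,\overline{\partial_\xi H'}+\bar H'\,\overline{\partial_\xi H''}=0 .
\]
Thus $\bar H'$ divides $\overline{\partial_\xi H'}$. The latter has smaller degree, so it is zero, and $\xi$ annihilates $U_{H'}$.
\end{proof}

The next statement is clear when $F$ and $G$ meet transversally along $Y$. We need it without that assumption.

\begin{lemma}[Gradients along an intersection]\label{lem:conormal}
Let $F,G\in\cF$ be distinct, let $Y$ be an irreducible component of $Z(F,G)$, and let $0\ne v\in Y\cap E$. If a form $P$ vanishes on $Y$, then $dP(v)\in U_F+U_G$.
\end{lemma}

\begin{proof}
For $i=1,2$, let
\[
R_i(x)=\operatorname{Res}_s\big(F(x+se_i),\,G(x+se_i)\big).
\]
The leading coefficients in $s$ are the nonzero constants $F(e_i)$ and $G(e_i)$. So $R_i$ is a form that vanishes at $x$ exactly when the line $x+\bC e_i$ meets $Z(F,G)$. It is invariant under translation by $e_i$, and it is nonzero by Lemma~\ref{lem:generic}(1).

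Suppose $\xi$ annihilates $U_F+U_G$. The coefficient of $s^j$ in $F(x+se_i)$ is $\partial_{e_i}^jF/j!$. Its $\xi$-derivative vanishes on $E$, because $\partial_\xi F$ does and $e_i\in E$. The same is true for $G$. Since $R_i$ is a polynomial in these coefficients, $\partial_\xi R_i$ vanishes on $E$. Hence $U_{R_i}\subseteq U_F+U_G$.

Let $H_i$ be an irreducible factor of $R_i$ that vanishes on $Y$. Lemma~\ref{lem:factor} gives $dH_i(v)\in U_F+U_G$. The form $H_i$ is also invariant under translation by $e_i$, so $\bar H_i$ does not involve $t_i$. It is therefore the restriction of $H_i$ to the span of the other two vectors $e_l$. These are generic for $H_i$, so $\bar H_i$ is a nonzero squarefree binary form.

By Lemma~\ref{lem:generic}(1), $v\notin\spn(e_1,e_2)$. So exactly one linear factor of $\bar H_i$ vanishes at $v$, and $dH_i(v)|_E$ is nonzero with kernel $\spn(e_i,v)$. The two kernels differ, so $dH_1(v)$ and $dH_2(v)$ are independent. Near $v$, the set $Z(H_1,H_2)$ is thus a manifold of codimension two. It contains $Y$, which also has codimension two, so the two agree near $v$. It follows that $dP(v)\in\spn(dH_1(v),dH_2(v))$.
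\end{proof}

\subsection{Counting degenerate intersections}

\begin{lemma}\label{lem:count}
There is a constant $c=c(d)\ge3$ with the following properties.
\begin{enumerate}
\item Let $P\in\cF$, and let $\Sigma\subset C_P$ have at most $d^2$ points. The forms $F\in\cF\setminus\{P\}$ with $C_P\cap C_F\subseteq\Sigma$ lie in at most $c$ classes of $\sim_P$.
\item For distinct $F,G\in\cF$, at most $c$ forms $P\in\cF\setminus\{F,G\}$ satisfy $\deg P<\deg F$ and $F\sim_PG$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The normalization of $C_P$ has at most $d^3$ points above $\Sigma$. Each $F$ in question cuts out an effective divisor of degree $\deg P\deg F\le d^2$ supported on these points. The number of such divisors is bounded in terms of $d$. If $F$ and $G$ give the same divisor, they have the same degree, and $\bar F/\bar G$ has no zeros or poles on the normalization. It is therefore a constant $\lambda$. Then $\bar F-\lambda\bar G\in(\bar P)$, and $F\sim_PG$ by Lemma~\ref{lem:generic}(2).

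(2) For such a $P$, some nonzero form $\bar F-\lambda\bar G$ has $\bar P$ as a proper factor. The reducible ternary forms of a given degree at most $d$, together with $0$, make up a Zariski closed set. It has equations whose degrees are bounded in terms of $d$. One of them is nonzero at $\bar F$, so only $O_d(1)$ values of $\lambda$ occur. Each value accounts for at most $d$ forms $P$, since the forms $\bar P$ are irreducible and pairwise non-proportional.
\end{proof}

\subsection{From forms to weighted arrangements}

\begin{definition}[$(K,r)$-arrangement]\label{def:arr}
Let $X$ be a set of size $m\ge1$. Let $(U_x)_{x\in X}$ be subspaces of dimension at most $r$ in a finite-dimensional complex space. For a subspace $W$, put $X_W=\{x:U_x\subseteq W\}$. A triple $(x,y,z)\in X^3$ is \emph{exceptional for $W$} if
\[
x\notin X_W\quad\text{and}\quad U_x\cap(U_y+U_z)\subseteq W .
\]
For $K\ge16$ and $r\ge1$, these subspaces together with weights $w:X^3\to\bR_{\ge0}$ form a \emph{$(K,r)$-arrangement} if:
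\begin{itemize}
\item[(A1)] $\sum_{y,z}w(x,y,z)\ge m/K$ for every $x$;
\item[(A2)] when any two of the three coordinates are fixed, the sum of $w$ over the third is at most $1$;
\item[(A3)] for every $W$ and every $x$, the triples $(x,y,z)$ that are exceptional for $W$ have total weight at most $1$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:reduction}
The spaces $(U_F)_{F\in\cF}$ admit weights that make them a $(K,r)$-arrangement with $K=(4c+4)/\delta$ and $r=\binom{d+1}2$.
\end{proposition}

\begin{proof}
For each $P\in\cF$ and each neighbor $F$ of $P$, we choose a nonempty set $\Gamma(P,F)$ of forms in $\rad(P,F)\cap\cF$ other than $P$ and $F$. There are three types of pairs $(P,F)$.
\begin{itemize}
\item \emph{Type 1:} $|[F]_P|\ge2$. Take $\Gamma(P,F)=[F]_P\setminus\{F\}$.
\item \emph{Type 2:} $|[F]_P|=1$ and $|[P]_F|\ge2$. Take $\Gamma(P,F)=[P]_F\setminus\{P\}$.
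\item \emph{Type 3:} $|[F]_P|=|[P]_F|=1$. Let $\Gamma(P,F)$ consist of any one third form in $\rad(P,F)\cap\cF$.
\end{itemize}
Put $w_0(P,F,G)=1/|\Gamma(P,F)|$ for $G\in\Gamma(P,F)$, and $w_0=0$ on all other triples. We show that $w=w_0/(2c+2)$ works. Property (A1) holds because $\delta(m-1)\ge\delta m/2$.

\paragraph{Proof of (A2).}
For fixed $(P,F)$, the sum of $w_0$ is at most $1$.

Fix $(P,G)$. In type 1, $F$ ranges within $[G]_P\setminus\{G\}$ and has weight $1/(|[G]_P|-1)$, for a total of at most $1$. In types 2 and 3, $F$ is alone in its $\sim_P$ class, and $C_P\cap C_F\subseteq C_P\cap C_G$. The last set has at most $d^2$ points by B\'ezout's theorem. So Lemma~\ref{lem:count}(1) allows at most $c$ such forms $F$.

Fix $(F,G)$. In type 1, $P$ divides a nonzero form $F-\lambda G$, so $\deg P\le\deg F$. By Lemma~\ref{lem:count}(2), at most $c$ such $P$ have smaller degree than $F$. If the degrees are equal, then $P\in\spn(F,G)$. Let $j$ be the number of forms of $\cF$ in this span. The class $[F]_P$ consists of all of them except $P$, so each of the $j-2$ possible $P$ has weight $1/(j-2)$. Type 2 contributes at most $1$, since $P\in[G]_F\setminus\{G\}$ and has weight $1/(|[G]_F|-1)$. In type 3, $P$ is alone in its $\sim_F$ class and $C_F\cap C_P\subseteq C_F\cap C_G$, so there are at most $c$ choices. The total is at most $2c+2$.

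\paragraph{Proof of (A3).}
Suppose $U_P\not\subseteq W$. In type 1 we have $P\mid F-\lambda G$. The scalar $\lambda$ is unique, so it lies in $k_0$. Lemma~\ref{lem:factor} gives $U_P\subseteq U_{F-\lambda G}\subseteq U_F+U_G$, and the triple is not exceptional.

Choose $\xi$ that annihilates $W$ but not $U_P$. Then $\overline{\partial_\xi P}$ is nonzero and has smaller degree than the irreducible form $\bar P$. So its set $\Sigma$ of zeros on $C_P$ has at most $d^2$ points.

Let $G\in\Gamma(P,F)$, and suppose that $C_P\cap C_F$ has a point $[v]\notin\Sigma$. Let $Y$ be a component of $Z(P,F)$ through $v$. It has codimension two and lies in $Z(F,G)$, so it is a component of $Z(F,G)$. By Lemma~\ref{lem:conormal}, $dP(v)\in U_P\cap(U_F+U_G)$. Also $dP(v)\notin W$, because $\partial_\xi P(v)\ne0$. So the triple is not exceptional.

Hence an exceptional triple $(P,F,G)$ of positive weight has $|[F]_P|=1$ and $C_P\cap C_F\subseteq\Sigma$. By Lemma~\ref{lem:count}(1) there are at most $c$ such $F$, and their total $w_0$-weight is at most $c$.
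\end{proof}

\section{Hypercontractive triples}\label{sec:hyper}

Throughout this section $1<p<2$. A \emph{random triple} $(a_1,a_2,a_3)$ takes values in a product $A_1\times A_2\times A_3$ of finite sets, and $\mu_i$ denotes the law of $a_i$.

\begin{definition}
A random triple is \emph{$p$-hypercontractive} if, for all $i\ne j$ and all nonnegative functions $\phi$ on $A_i$ and $\psi$ on $A_j$,
\[
\bE[\phi(a_i)\psi(a_j)]\le\|\phi\|_{L^p}\|\psi\|_{L^p}.
\]
\end{definition}

\subsection{Constructing hypercontractive triples}

\begin{lemma}[Extremal triples]\label{lem:extremal}
Let $\omega:A_1\times A_2\times A_3\to\bR_{\ge0}$ be nonzero. Suppose that $f_1,f_2,f_3$ maximize
\[
\sum_{a_1,a_2,a_3}\omega(a_1,a_2,a_3)f_1(a_1)f_2(a_2)f_3(a_3)
\]
among nonnegative functions with $\|f_i\|_p=1$, and let $M$ be the maximum. Then the random triple with law $\omega f_1f_2f_3/M$ has marginals $\mu_i=f_i^p$ and is $p$-hypercontractive.
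\end{lemma}

\begin{proof}
For nonnegative $\phi_i$, maximality applied to the functions $f_i\phi_i$ gives
\[
\bE\prod_{i=1}^3\phi_i(a_i)\le\prod_{i=1}^3\Big(\sum_a f_i(a)^p\phi_i(a)^p\Big)^{1/p}.
\]
Take $\phi_i=1+\tau\one_{\{a\}}$ with $|\tau|<1$, and let the other two functions be $1$. Equality holds at $\tau=0$, so the derivatives of the two sides agree there. This says $\mu_i(a)=f_i(a)^p$. Setting one function equal to $1$ in the displayed inequality now gives hypercontractivity.
\end{proof}

\subsection{Dependencies in a hypercontractive triple}

The next proposition places most dependencies of a hypercontractive triple in one small subspace. The parameter $L$ enters the exponent only through $\log\log L$.

\begin{proposition}\label{prop:key}
Let $(a_1,a_2,a_3)$ be $p$-hypercontractive. Attach to each $a\in A_1\sqcup A_2\sqcup A_3$ a subspace $U_a\subseteq V$ of dimension at most $\rho$, where $\rho\ge1$. Let $L\ge1$, and let $\cE$ be an event such that
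\begin{equation}\label{eq:kernel}
\Pr[\cE,\ a_i=a,\ a_j=b]\le L\,\mu_i(a)\mu_j(b)\qquad\text{for all }i\ne j\text{ and all }a,b .
\end{equation}
Put $\gamma=p'/p$, and let $t\ge1$ be an integer with $\gamma^{t-1}\ge\log L$. Then there is a subspace $W$ with $\dim W\le(100\rho)^{2t+2}$ such that
\[
\Pr\big[\cE\text{ and }U_{a_1}\cap(U_{a_2}+U_{a_3})\not\subseteq W\big]\le1/4 .
\]
\end{proposition}

\begin{proof}
Discard the values of probability zero. Put $\theta=1/(100\rho)$ and $\sigma=\theta^{2t+1}/3$. Apply Lemma~\ref{lem:scaling} with the weights $\mu_1,\mu_2,\mu_3$ on the disjoint union. We get $W$ with $\dim W\le6\rho/\sigma\le(100\rho)^{2t+2}$, and an inner product on $V/W$ with $\bE\,\Pi_{a_i}\preceq\sigma I$ for each $i$. We will show that
\begin{equation}\label{eq:corr}
\bE\big[\one_\cE\tr(\Pi_{a_i}\Pi_{a_j})\big]\le2\rho\theta=1/50\qquad(i\ne j).
\end{equation}
By Lemma~\ref{lem:angle}, the probability in the statement is then at most $4\cdot3/50<1/4$.

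\paragraph{Few large singular values.}
Fix $i\ne j$ and define $T:L^2(\mu_j)\to L^2(\mu_i)$ by
\[
T\psi(a)=\bE[\one_\cE\,\psi(a_j)\mid a_i=a].
\]
The adjoint $T^*$ has the same form with $i$ and $j$ exchanged, so each bound below holds for $T^*$ too. Jensen's inequality gives $|T\psi|^u\le T(|\psi|^u)$ for $u\ge1$. In particular, the singular values $s_l$ of $T$ are at most $1$.

By hypercontractivity and duality, $\|T\psi\|_{L^{\gamma p}}\le\|\psi\|_{L^p}$. For $q\ge p$ it follows that
\[
\|T\psi\|_{L^{\gamma q}}^{q/p}\le\big\|T(|\psi|^{q/p})\big\|_{L^{\gamma p}}\le\big\||\psi|^{q/p}\big\|_{L^p}=\|\psi\|_{L^q}^{q/p}.
\]
By \eqref{eq:kernel} and Jensen's inequality, we also have $\|T\psi\|_{L^\infty}\le L^{1/q}\|\psi\|_{L^q}$.

Let $S$ be the alternating product $\cdots TT^*T$ with $t$ factors. The first $t-1$ factors to be applied map $L^2$ to $L^{2\gamma^{t-1}}$ with norm at most $1$. The last maps that space to $L^\infty$ with norm at most $L^{1/(2\gamma^{t-1})}\le\sqrt e$. So every row of the kernel of $S$ has $L^2$ norm at most $\sqrt e$, and
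\[
\sum_ls_l^{2t}=\|S\|_{\HS}^2\le e .
\]
Thus at most $3\theta^{-2t}$ singular values exceed $\theta$.

\paragraph{Small correlation.}
Write the kernel of $T$ with respect to $\mu_i\times\mu_j$ as $\sum_ls_l\phi_l(a)\psi_l(b)$, with real orthonormal systems $(\phi_l)$ and $(\psi_l)$. Put $\Phi_l=\bE[\phi_l(a_i)\Pi_{a_i}]$ and $\Psi_l=\bE[\psi_l(a_j)\Pi_{a_j}]$. The left side of \eqref{eq:corr} equals
\[
\sum_ls_l\tr(\Phi_l\Psi_l)\le\sum_ls_l\|\Phi_l\|_{\HS}\|\Psi_l\|_{\HS}.
\]
Bessel's inequality, applied to each matrix entry, gives $\sum_l\|\Phi_l\|_{\HS}^2\le\bE\|\Pi_{a_i}\|_{\HS}^2\le\rho$. Next let $a,a'$ be independent with law $\mu_i$. Since $\tr(\Pi_a\Pi_{a'})$ is symmetric and nonnegative,
\[
\|\Phi_l\|_{\HS}^2=\bE\big[\phi_l(a)\phi_l(a')\tr(\Pi_a\Pi_{a'})\big]\le\bE\big[\phi_l(a)^2\tr(\Pi_a\Pi_{a'})\big]\le\rho\sigma .
\]
The same two bounds hold for the $\Psi_l$. So the terms with $s_l\le\theta$ contribute at most $\rho\theta$, by Cauchy--Schwarz. The others contribute at most $3\theta^{-2t}\rho\sigma=\rho\theta$. This proves \eqref{eq:corr}.
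\end{proof}

\section{Proof of the robust Sylvester--Gallai theorem}\label{sec:proof}

Until Section~\ref{sec:finish} we work with a fixed $(K,r)$-arrangement on a set $X$ of size $m$. We begin with three consequences of (A2) and (A3).

\begin{lemma}\label{lem:ineq}
Let $f,g,h:X\to\bR_{\ge0}$.
\begin{enumerate}
\item For every $x$, we have $\sum_{y,z}w(x,y,z)g(y)h(z)\le\|g\|_2\|h\|_2$.
\item We have $\sum_{x,y,z}w(x,y,z)f(x)g(y)h(z)\le\|f\|_{5/4}\|g\|_{5/3}\|h\|_{5/3}$. The same holds with the exponents permuted.
\item For every $W$, the sum of $w(x,y,z)f(x)g(y)h(z)$ over the triples exceptional for $W$ is at most $\|f\|_2\|g\|_2\|h\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item 1 follows from Cauchy--Schwarz and (A2). For item 2, write
\[
fgh=(g^{5/3}h^{5/3})^{1/5}(f^{5/4}g^{5/3})^{2/5}(f^{5/4}h^{5/3})^{2/5}.
\]
Apply H\"older's inequality with respect to $w$, and then (A2) to each factor. For item 3, Cauchy--Schwarz bounds the sum by $(\sum wf^2)^{1/2}(\sum wg^2h^2)^{1/2}$, with both sums over the exceptional triples. Use (A3) for the first factor and (A2) for the second.
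\end{proof}

\subsection{Controlling the total dimension}

This subsection is needed only for Proposition~\ref{prop:trdeg}.

\begin{lemma}\label{lem:rank}
We have $\dim\sum_xU_x\le50r^2K$.
\end{lemma}

\begin{proof}
This is trivial if $m\le2K$, so let $m>2K$. Apply Lemma~\ref{lem:scaling} with weights $1/m$ and $\sigma=1/(25rK)$. This gives $W$ with $\dim W\le50r^2K$. Let $X'=X\setminus X_W$. For $x\in X'$, the non-exceptional triples starting with $x$ have weight at least $m/K-1\ge m/2K$. By Lemma~\ref{lem:angle} and (A2),
\[
\frac{|X'|m}{8K}\le3\sum_{x,y}\tr(\Pi_x\Pi_y)\le3\sigma m\sum_x\tr\Pi_x\le\frac{3|X'|m}{25K}.
\]
Since $1/8>3/25$, the set $X'$ is empty.
\end{proof}

\subsection{Controlling most of the arrangement}

\begin{lemma}\label{lem:most}
There are a number $\rho=(\log K)^{O_r(1)}$ with $\rho\geq r$, a partition $X=X_0\sqcup X_1\sqcup\dots\sqcup X_N$, and subspaces $W_1,\dots,W_N$ of dimension at most $\rho$ such that:
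\begin{enumerate}
\item $|X_0|<m/4K$ and $1\le N\le2^{14}K^7$;
\item for $1\le a\le N$, the part $X_a$ is nonempty and $U_x\subseteq W_a$ for all $x\in X_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show that for every $B\subseteq X$ with $|B|\ge m/4K$, some $W$ of dimension at most $\rho$ satisfies
\begin{equation}\label{eq:piece}
|B\cap X_W|\ge m/(2^{14}K^7).
\end{equation}
The lemma follows by starting from $B=X$ and repeatedly removing $B\cap X_W$ from $B$.

Apply Lemma~\ref{lem:extremal} with $p=5/3$ to the restriction of $w$ to $B\times X\times X$. Testing constant functions and using (A1), we get $M\ge|B|^{2/5}m^{-1/5}/K$. Hence
\begin{equation}\label{eq:M}
M^5\ge m/(16K^7).
\end{equation}
If $M\le4$, the right side of \eqref{eq:piece} is at most $1$, and $W=U_x$ works for any $x\in B$. So assume $M>4$.

For any set $Y$, H\"older's inequality gives $\|f_i\one_Y\|_{5/4}\le|Y|^{1/5}$. By Lemma~\ref{lem:ineq}(2), the extremal triple therefore satisfies
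\begin{equation}\label{eq:spread}
\Pr[a_i\in Y]\le|Y|^{1/5}/M .
\end{equation}
Let $\cE$ be the event that
\[
\frac1{24m}\le\mu_i(a_i)\le\Big(\frac{24}M\Big)^5\qquad\text{for }i=1,2,3 .
\]
Each lower bound fails with probability at most $1/24$, since $a_i$ takes at most $m$ values. Each upper bound fails for at most $(M/24)^5$ values, and so with probability at most $1/24$ by \eqref{eq:spread}. Thus $\Pr[\cE]\ge3/4$.

Recall that $f_i=\mu_i^{3/5}$. For the values allowed by $\cE$, we have both $f_i\le(24m)^{2/5}\mu_i$ and $f_i\le(24/M)^3$. Use the first bound for two coordinates, and the second bound with (A2) for the remaining one. This gives
\[
\Pr[\cE,\ a_i=a,\ a_j=b]\le\frac{(24m)^{4/5}\,24^3}{M^4}\,\mu_i(a)\mu_j(b).
\]
By \eqref{eq:M}, condition \eqref{eq:kernel} holds with $L=24^4\cdot16K^7$.

Apply Proposition~\ref{prop:key} with $\gamma=3/2$ and the least admissible $t$, so that $t=O(\log\log K)$. It gives a subspace $W$ of dimension at most $\rho:=(100r)^{2t+2}$. With probability at least $1/2$ we have $U_{a_1}\cap(U_{a_2}+U_{a_3})\subseteq W$, and then either $a_1\in X_W$ or the triple is exceptional for $W$. Since $\|f_i\|_2\le\|f_i\|_p=1$, Lemma~\ref{lem:ineq}(3) bounds the probability of the second case by $1/M<1/4$. So $\Pr[a_1\in B\cap X_W]\ge1/4$. Now \eqref{eq:spread} gives $|B\cap X_W|\ge(M/4)^5$, and \eqref{eq:piece} follows from \eqref{eq:M}.
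\end{proof}

\subsection{Controlling an arbitrary distribution}

We now obtain the exponent $2$. The distribution below may be supported on an arbitrarily small part of $X$.

\begin{theorem}\label{thm:piece}
Let $0<\eps\le1/4$, and let $\nu$ be a probability distribution on $X$. There is a subspace $W$ with
\[
\dim W\le\exp\Big(O_r\big(\eps^{-1}(\log\log K)^2\big)\Big)\qquad\text{and}\qquad\nu(X_W)\ge2^{-40}K^{-2-64\eps}.
\]
\end{theorem}

\begin{proof}
Take the partition from Lemma~\ref{lem:most}. Define $p$ by $1/p=1/2+\eps$. Then $1/p'=1/2-\eps$ and $\gamma=p'/p\ge1+4\eps$. On $X\times[N]\times[N]$ put
\[
\omega(x,a,b)=\frac{\nu(x)^{1/p'}}{\sqrt{|X_a||X_b|}}\sum_{y\in X_a,\ z\in X_b}w(x,y,z).
\]

\paragraph{The maximum is large.}
Test $\omega$ on the functions $x\mapsto\nu(x)^{1/p}$, $a\mapsto\sqrt{|X_a|}$ and $b\mapsto\sqrt{|X_b|}$. The first has $p$-norm $1$. Each of the other two has $p$-norm at most $N^\eps\sqrt m$, by H\"older's inequality. By (A1) and (A2), the value obtained is
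\[
\sum_x\nu(x)\sum_{y,z\notin X_0}w(x,y,z)\ge\frac mK-2|X_0|\ge\frac m{2K}.
\]
So Lemma~\ref{lem:extremal} provides maximizers $f_1,f_2,f_3$ with
\begin{equation}\label{eq:M2}
M\ge\frac1{2KN^{2\eps}} .
\end{equation}

For $a\in[N]$ and $y\in X_a$, put $g(y)=f_2(a)/\sqrt{|X_a|}$ and $h(y)=f_3(a)/\sqrt{|X_a|}$. Let $g=h=0$ on $X_0$. Since $p<2$, each of $f_1,g,h$ has $2$-norm at most $1$. Draw $(x,y,z)\in X^3$ with probability
\begin{equation}\label{eq:law}
\nu(x)^{1/p'}f_1(x)g(y)h(z)\,w(x,y,z)/M .
\end{equation}
Let $a_1=x$, and let $a_2$ and $a_3$ index the parts that contain $y$ and $z$. Then $(a_1,a_2,a_3)$ is the extremal triple of Lemma~\ref{lem:extremal}, so it is $p$-hypercontractive.

\paragraph{Finding a subspace.}
Let $\cE$ be the event that $\mu_2(a_2)$ and $\mu_3(a_3)$ are both at least $1/8N$. Then $\Pr[\cE]\ge3/4$. Every pair of coordinates includes some $j\in\{2,3\}$. The probability $\Pr[\cE,\ a_i=a,\ a_j=b]$ is at most $\mu_i(a)$, and it is zero unless $\mu_j(b)\ge1/8N$. So \eqref{eq:kernel} holds with $L=8N$.

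Apply Proposition~\ref{prop:key}, attaching the spaces $U_x$ to the first coordinate and the spaces $W_a$ to the other two. We may take $t=O(\eps^{-1}\log\log K)$. We obtain a subspace $W'$ of dimension at most $(100\rho)^{2t+2}$, which is within the claimed bound. With probability at least $1/2$,
\[
U_x\cap(U_y+U_z)\subseteq U_x\cap(W_{a_2}+W_{a_3})\subseteq W' .
\]
Therefore one of the following two cases occurs.

\paragraph{Case 1: $x\in X_{W'}$ with probability at least $1/4$.}
By \eqref{eq:law}, Lemma~\ref{lem:ineq}(1) and H\"older's inequality,
\[
\frac M4\le\sum_{x\in X_{W'}}\nu(x)^{1/p'}f_1(x)\le\nu(X_{W'})^{1/p'} .
\]
Take $W=W'$.

\paragraph{Case 2: $(x,y,z)$ is exceptional for $W'$ with probability at least $1/4$.}
By \eqref{eq:law} and Lemma~\ref{lem:ineq}(3), we have $M/4\le\max_x\nu(x)^{1/p'}$. Take $W=U_x$ for an element $x$ that attains this maximum.

\medskip
In both cases \eqref{eq:M2} gives $\nu(X_W)\ge(M/4)^{p'}\ge(8KN^{2\eps})^{-p'}$. Finally, $p'\le2+8\eps\le4$ and $N^{8\eps}\le2^{28}K^{56\eps}$, which yields the stated bound.
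\end{proof}

\subsection{Proofs of the upper bounds}\label{sec:finish}

The statements are trivial when $|\cF|\le1$. Otherwise, Proposition~\ref{prop:reduction} gives a $(K,r)$-arrangement on $X=\cF$, with $K=O_d(1/\delta)$ and $r=O_d(1)$. Choose
\[
\eps=\frac{\log\log K}{4\sqrt{\log K}}\in(0,1/4].
\]
By Theorem~\ref{thm:piece}, there are an integer $s\ge1$ and a number $0<\beta\le1/2$ with
\[
s\le\exp\big(O_d(\sqrt\kappa\log\kappa)\big),\qquad\beta^{-1}\le\delta^{-2}\exp\big(O_d(\sqrt\kappa\log\kappa)\big),
\]
such that every distribution $\nu$ on $\cF$ has $\nu(X_W)\ge\beta$ for some $W$ of dimension at most $s$. For any such $W$, Lemma~\ref{lem:generic}(3) gives $\trdeg X_W\le s$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $B\subseteq\cF$ be a basis of $\spn\cF$, and let $\nu$ be uniform on $B$. For the corresponding $W$, the set $B\cap X_W$ is linearly independent and has transcendence degree at most $s$. By Lemma~\ref{lem:span},
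\[
\beta|B|\le|B\cap X_W|\le\binom{s+d}d\le(s+1)^d .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Let $\cW$ be the finite family of subspaces of dimension at most $s$ that are sums of some of the $U_x$. Replacing $W$ by $\sum_{x\in X_W}U_x$ does not change $X_W$, so the subspaces above may be taken from $\cW$. Put $R_x=\{W\in\cW:U_x\subseteq W\}$. By the minimax theorem, some distribution on $\cW$ gives measure at least $\beta$ to every $R_x$.

Suppose the sets $R_x$ shatter $\{W_1,\dots,W_j\}$. For each $i\ge2$, some $U_x$ then lies in $W_1\cap\dots\cap W_{i-1}$ but not in $W_i$. So these intersections strictly decrease, and $j\le s+1$.

The net theorem of Haussler and Welzl \cite{HW87} states that in a set system of VC dimension at most $v$, the sets of measure at least $\beta$ can all be hit with $O((v/\beta)\log(v/\beta))$ points. Applying it with $v=s+1$, we get $O((s/\beta)\log(s/\beta))$ subspaces $W\in\cW$ whose sets $X_W$ cover $\cF$.
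\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trdeg}]
Lemmas~\ref{lem:generic}(3) and~\ref{lem:rank} give $\trdeg\cF\le50r^2K=O_d(1/\delta)$. For $d=2$, apply Lemma~\ref{lem:span}.
\end{proof}

\section{Configurations of large dimension}\label{sec:lower}

The construction uses $2k$ translates of a Boolean cube whose dimension is logarithmic in $k$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $q$ be large in terms of $d$, and put $k=\lceil(3/2)^q\rceil$. The variables are $u_1,u_2$, $a_1,\dots,a_k$, $b_1,\dots,b_k$ and $y_1,\dots,y_q$. For $I\subseteq[q]$, write $y_I=\sum_{l\in I}y_l$. For a nonzero linear form $\ell$ that does not involve $u_1$ or $u_2$, put
\[
Q(\ell)=u_1u_2^{d-1}+\ell^d .
\]
This form has degree one in $u_1$, with coprime coefficients, so it is irreducible. Note that $Q(\ell)-Q(\ell')$ is divisible by $\ell-\ell'$.

Let $\cF$ consist of the following four families, where $i,j\in[k]$ and $I,J\subseteq[q]$.
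\begin{enumerate}
\item The linear forms $b_j+y_I$.
\item The nonzero linear forms in $y_1,\dots,y_q$ with coefficients in $\{0,\pm1\}$, one from each pair $\pm z$.
\item The forms $Q(a_i+y_I)$.
\item The forms $Q(a_i-b_j+y_J)$ with $|J|=d-2$.
\end{enumerate}
No two of these are proportional. For large $q$,
\[
|\cF|\le2k2^q+3^q+k^2\binom q{d-2}\le4k2^q .
\]
We check, family by family, that every form has at least $2^{q-d}$ neighbors.
\begin{enumerate}
\item For each $I'\ne I$, the form $b_j+y_{I'}$ is a neighbor of $b_j+y_I$. The third form is $\pm(y_I-y_{I'})$.
\item Given $z$, there are at least $2^q$ choices of $z'$ such that $z'$ and $z-z'$ both have coefficients in $\{0,\pm1\}$. Unless $z'\in\{0,z\}$, the forms $z$, $z'$ and $z-z'$ are pairwise independent. Up to sign, this gives at least $2^{q-1}-1$ neighbors.
\item For each $I'\ne I$, the form $\pm(y_I-y_{I'})$ is a neighbor of $Q(a_i+y_I)$. The third form is $Q(a_i+y_{I'})$. This gives at least $(2^q-1)/2$ neighbors.
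\item For each of the $2^{q-d+2}$ sets $I$ disjoint from $J$, the form $b_j+y_I$ is a neighbor of $Q(a_i-b_j+y_J)$. The third form is $Q(a_i+y_{I\cup J})$.
\end{enumerate}
So $\cF$ is a $(\delta,d)$-radical SG configuration whenever $\delta\le2^{-d-2}/k$.

Within the fourth family, the monomial $a_ib_j\prod_{l\in J}y_l$ occurs only in $Q(a_i-b_j+y_J)$. That family is therefore linearly independent, and $\dim\spn\cF\ge k^2\binom q{d-2}$. Given a small $\delta$, take the largest $q$ with $\delta\le2^{-d-2}/k$. Then $k=\Theta_d(1/\delta)$ and $q=\Theta_d(\kappa)$, which proves the theorem.
\end{proof}

\section{Conclusion and open problems}\label{sec:conclusion}

For every fixed $d\ge2$, the largest dimension of a $(\delta,d)$-radical SG configuration is $\delta^{-2-o(1)}$. For $d=2$ it is $\Theta(\delta^{-2})$.

For $d\ge3$ we have not determined the factor that multiplies $\delta^{-2}$. It lies between $\Omega_d(\kappa^{d-2})$ and $\exp(O_d(\sqrt\kappa\log\kappa))$. Our loss comes from balancing $K^{O(\eps)}$ against the dimension bound in Theorem~\ref{thm:piece}. Is the lower bound the truth?

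A second question concerns robust product configurations, in which different components of $Z(P,F)$ may lie in different third hypersurfaces. Lemma~\ref{lem:conormal} applies to them as it stands. However, our construction of the weights uses a single form that vanishes on all of $Z(P,F)$. We do not know whether the exponent remains $2$ in that setting.

\appendix

\section{Proof of the scaling lemma}\label{app:scaling}

\begin{proof}[Proof of Lemma~\ref{lem:scaling}]
Choose $W$ to maximize $\sum_a\mu_a\dim(U_a\cap W)-\frac\sigma2\dim W$. This expression takes only finitely many values, and comparison with the zero subspace gives the bound on $\dim W$.

Replace $V$ by $V/W$ and each $U_a$ by its image. For $W'\supseteq W$, the image of $U_a$ meets $W'/W$ in dimension $\dim(U_a\cap W')-\dim(U_a\cap W)$. So by maximality, after this replacement,
\begin{equation}\label{eq:stable}
\sum_a\mu_a\dim(U_a\cap Y)\le\frac\sigma2\dim Y\qquad\text{for every subspace }Y\subseteq V .
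\end{equation}
We may assume $V=\bC^D$ with $D\ge1$, and we may discard the $U_a$ that are zero. Let the columns of $M_a$ be a basis of $U_a$. For Hermitian matrices with $0\prec A\preceq I$, put
\[
\varphi(A)=\sum_a\mu_a\log\det(M_a^*AM_a)-\sigma\log\det A .
\]

\paragraph{The minimum of $\varphi$ is attained.}
It suffices to show that every sequence with $\det A\to0$ has a subsequence along which $\varphi(A)\to\infty$. Write the eigenvalues of $A$ as $e^{-t_1},\dots,e^{-t_D}$, where $t_1\ge\dots\ge t_D\ge t_{D+1}:=0$. Pass to a subsequence along which corresponding orthonormal eigenbases converge to a basis $v_1,\dots,v_D$.

Let $Y_i=\spn(v_1,\dots,v_i)$ and $J_a=\{i:U_a\cap Y_i\ne U_a\cap Y_{i-1}\}$. The space $U_a$ has a basis with one vector in $Y_i\setminus Y_{i-1}$ for each $i\in J_a$. So in the limit basis, the maximal minor of $M_a$ with rows $J_a$ is nonzero. By continuity and the Cauchy--Binet formula in the eigenbasis of $A$, far enough along the subsequence we have
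\[
\log\det(M_a^*AM_a)\ge-\sum_{i\in J_a}t_i-O(1)=-\sum_{i=1}^D(t_i-t_{i+1})\dim(U_a\cap Y_i)-O(1).
\]
Together with \eqref{eq:stable}, this gives $\varphi(A)\ge\frac\sigma2\sum_it_i-O(1)$, which tends to infinity.

\paragraph{The minimizer gives the inner product.}
Let $A$ minimize $\varphi$, and use it as the inner product on $V$. For a unit vector $v$ and $0\le\tau<1$, let $A_\tau$ be the matrix of the form $u\mapsto\|u\|^2-\tau|\langle u,v\rangle|^2$. Then $0\prec A_\tau\preceq A\preceq I$, so
\[
0\le\varphi(A_\tau)-\varphi(A)=\sum_a\mu_a\log\big(1-\tau\|\Pi_av\|^2\big)-\sigma\log(1-\tau).
\]
Dividing by $\tau$ and letting $\tau\to0^+$ gives $\sum_a\mu_a\|\Pi_av\|^2\le\sigma$, as required.
\end{proof}

\end{document}
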